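\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bX}{\boldsymbol X}
\newcommand{\bY}{\boldsymbol Y}
\newcommand{\bL}{\mathbb L}
\newcommand{\bT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cV}{\mathcal V}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fC}{\mathfrak C}
\newcommand{\ts}{\widetilde s}
\newcommand{\tE}{\widetilde E}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\can}{\mathrm{can}}
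\newcommand{\rel}{\mathrm{rel}\infty}
\newcommand{\Specan}{\operatorname{Spec}^{\mathrm{an}}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\re}{\operatorname{Re}}
\title{Virtual Classes for CY $4$-folds:\\ Deformation Invariance without Exactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\hfill
\begin{minipage}{0.66\textwidth}
\small\raggedright\itshape
The authors do not know whether Theorem 3.7(c) holds for $-2$-shifted
presymplectic $(\bX,\omega^*_{\bX})$ which are not symplectic.
\par\smallskip
{\upshape\raggedleft D.~Borisov and D.~Joyce,~\cite[Remark~3.9]{BJ}\par}
\end{minipage}
\bigskip

\begin{abstract}
Let $f:\bX\to B$ be a derived complex-analytic space with an oriented relative $(-2)$-shifted symplectic form. Karpov proved that the integral virtual classes of the fibres are deformation invariant if $B$ is smooth and the form is locally exact. We remove both hypotheses. The reason is that a component of a fibre on which exactness fails by more than a nilpotent is null-bordant.

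Our construction uses no Darboux theorem. It gives a virtual class for every oriented nondegenerate two-form of degree $-2$, closed or not, and answers a question of Borisov and Joyce. It also gives relative classes over singular bases, and a refinement involving vanishing cycles.

Finally, we show that closedness cannot be dropped from deformation invariance, even for proper families.
\end{abstract}

\section{Introduction}

\subsection{Deformation invariance in dimension four}

\subsubsection{}
Moduli spaces of sheaves on Calabi--Yau $4$-folds carry $(-2)$-shifted symplectic forms \cite{PTVV}. Borisov and Joyce \cite{BJ} used these forms to define virtual classes in integral homology, and Oh and Thomas \cite{OT,OTII} gave an algebraic construction. Karpov \cite{K} has extended the first construction to derived complex-analytic spaces, as a foundation for \cite{KT}. All of these works rest on the Darboux theorem of \cite{BBJ} or on its analytic version.

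\subsubsection{}
The first proofs of deformation invariance used a Darboux theorem in families, which is false in general: see \cite[Remark~5.2]{BKP} and \cite[Remark~5.2.6]{Park}. Park repaired the algebraic theory by restricting to the locus in the base where the symplectic form is \emph{exact}. He also showed that no bivariant class exists without this restriction. In the same way, the main theorem of Karpov \cite[Theorem~1.3]{K} assumes that the form is locally exact. It also assumes that the base is a manifold.

For moduli of sheaves, exactness is the vanishing of the period $\int\operatorname{ch}_2\cup\,\Omega$ \cite[Theorem~D]{Park}. This is automatic for points and curves, but not for surfaces or for general sheaves of higher rank.

\subsubsection{}
We show that the virtual classes of the fibres are deformation invariant without any exactness. Here is the idea. Locally the moduli space is the zero locus of a section $s$ of a quadratic bundle $(E,q)$. Borisov and Joyce split $E$ into a positive and a negative part for $\re q$, and replace $s=s^++s^-$ by $s^+$. Now
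\[
 |s^+|^2-|s^-|^2=\re q(s,s).
\]
Thus $s^+$ and $s$ have the same zeros as soon as the \emph{inequality} $\re q(s,s)\ge0$ holds to leading order. The equation $q(s,s)=0$ is not needed.

In a symplectic family, $q(s,s)$ agrees to leading order with a formal function $w$ on the base, which measures the failure of exactness. If $w$ is not nilpotent, there is a real ray along which it is positive. The construction works over this ray, and the nearby fibres are empty. We obtain a null-bordism of the central fibre.

\subsubsection{}
Several ingredients are due to others. The function $w$ is the formal version of the function underlying Park's locked forms \cite{Park}, and we compute it by the evaluation map of \cite[Lemma~9.1]{K}. Dividing by a negative subbundle, and the rule for orientations, come from \cite{BJ}. Global charts and normal cones were used to study the Borisov--Joyce class of a projective scheme in \cite{OTII}. Our estimate along arcs is close to Behrend's treatment of almost closed one-forms \cite{Behrend} and to the cone reduction of Kiem and Li \cite{KL}.

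\subsection{Main statements}

All complex-analytic spaces are Hausdorff and second countable. The base $B$ is a classical complex-analytic space, \emph{possibly singular or nonreduced}. For a derived complex-analytic space $f:\bX\to B$ we write $X$ for the classical truncation. We assume that $\bL_{\bX/B}$ is perfect of constant rank $d$.

\subsubsection{Virtual classes without closedness}

\begin{thm}\label{thm:A}
Let $\bX$ be a derived complex-analytic space with an oriented nondegenerate two-form of degree $-2$, not necessarily closed. Then $X$ underlies an oriented derived smooth manifold of virtual dimension $d$, canonical up to an oriented bordism with underlying space $X\times[0,1]$. In particular, there is a canonical class
\[
 [\bX]^{\vir}\in H_d^{\BM}(X;\ZZ).
\]
If the form is symplectic and $X$ is compact, this is the class of \cite[Theorem~1.2]{K}.
\end{thm}

The question in the epigraph is answered affirmatively in Remark~\ref{rem:BJ}.

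\subsubsection{Deformation invariance}

Given a relative symplectic form, Proposition~\ref{prop:potential} associates to each connected component $C$ of a fibre $X_u$ a \emph{potential} $w_C\in\hO_{B,u}$. The form is locally exact if and only if all potentials vanish. The following is our main result.

\begin{thm}\label{thm:B}
Let $B$ be any complex-analytic space, and let $f:\bX\to B$ have an oriented relative $(-2)$-shifted symplectic form $\omega$. Then:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $w_C$ is not nilpotent, then $[\bX_u]^{\vir}$ restricts to zero in $H_d^{\BM}(C;\ZZ)$.
\item If $u_0,u_1$ lie in the same connected component of $B$, then
\[
 (i_{u_0})_*[\bX_{u_0}]^{\vir}=(i_{u_1})_*[\bX_{u_1}]^{\vir}
 \quad\text{in }H_d^{\BM}(X;\ZZ),
\]
where $i_u:X_u\to X$ is the inclusion. If $f$ is proper, the equality holds in $H_d(X;\ZZ)$, and the derived smooth manifolds of the two fibres are oriented bordant.
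\item If $B$ is a manifold, then on each connected component of $X$ either $\omega$ is locally exact, or the virtual classes of all fibres vanish.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:open}
Let $f:\bX\to B$ be relatively $(-2)$-shifted symplectic. Let $C$ be a compact connected component of $X_u$ which is orientable and has nonzero virtual class. Then $f$ maps every neighbourhood of $C$ onto a neighbourhood of $u$.
\end{cor}

For example, let $\bX$ be a relative symplectic moduli space of sheaves or complexes on a smooth projective family of Calabi--Yau $4$-folds. If the class of $C$ is nonzero, then the Chern character of the objects in $C$ remains algebraic on all nearby fibres. So the integral virtual class vanishes whenever $\operatorname{ch}_2$ does not remain of type $(2,2)$, however high the order of the obstruction. This vanishing appears as a heuristic in \cite[\S1.4]{BKP}, where cosections are used to treat obstructions of first order.

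\subsubsection{Relative classes}

We use Pardon's relative homology $H_k^{\rel}(X/B;\ZZ)=H^{-k}(X,f^!\ZZ_B)$ \cite{Pardon}.

\begin{thm}\label{thm:C}
In the situation of Theorem~\ref{thm:B}, let $W$ be a holomorphic function on $B$ such that $w_C-W$ is nilpotent for every $C$. Put $B^+=\{\re W\ge0\}$, which contains $f(X)$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item For every manifold $S$ and smooth map $S\to B^+$, the space $X\times_BS$ underlies a relatively oriented derived smooth manifold over $S$ of virtual dimension $d+\dim_{\RR}S$. It is canonical up to a bordism over $S$ with underlying space $(X\times_BS)\times[0,1]$.
\item If $X$ has bounded embedding dimension, there is a canonical class in $H_d^{\rel}(X/B^+;\ZZ)$, compatible with base change and with restriction to open subsets. It defines a natural transformation
\[
 f^*\Phi_W(-)[d]\longrightarrow f^!(-),
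\]
where $\Phi_W=\mathbf R\Gamma_{B^+}(-)|_{W^{-1}(0)}$ is the vanishing cycle functor.
\end{enumerate}
\end{thm}

For $W=0$ this extends the existence and uniqueness statements of \cite[Theorems~1.3 and~11.3]{K} to singular bases. For general $W$ and smooth $B$, part (ii) gives an integral map from vanishing cohomology to $H^{\BM}_*(X;\ZZ)$, of the kind anticipated in the introduction to \cite{Park}. In the algebraic setting, such Lagrangian classes have been announced by Khan, Kinjo, Park and Safronov (see \cite[\S2.2]{Liu}), and a $K$-theoretic version is in \cite{CO}. We do not compare our map with theirs.

\subsubsection{Sharpness}

In view of Theorem~\ref{thm:A}, one may ask whether Theorem~\ref{thm:B}(ii) needs closedness. It does.

\begin{thm}\label{thm:D}
There is a proper family $\bX\to\C$ with an oriented nondegenerate relative two-form of degree $-2$ and with $d=2$, such that $X_u=\varnothing$ for $u\ne0$ and $[\bX_0]^{\vir}\neq0$ in $H_2(X;\ZZ)$.
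\end{thm}

By Park's example, recalled in Remark~\ref{rem:Park}, one cannot replace $B^+$ by $B$ in Theorem~\ref{thm:C}(ii). So the class of one space needs only nondegeneracy, deformation invariance needs closedness, and exactness is needed only for a relative class over the whole base.

The class in Theorem~\ref{thm:D} has order two, and we do not know a proper example with rational coefficients. Our results concern homology and bordism; we do not treat Chow groups.

\section{Background material}\label{sec:background}

We use the conventions of \cite[\S\S2--3]{K}.

\subsection{Presentations}

A \emph{presentation} of $\bX/B$ is an equivalence over $B$ of an open subspace of $\bX$ with $\Specan A$, where $U\subset B\times\C^n$ is open and
\[
 A=\cO_U[z_a,y_j],\qquad |z_a|=-1,\quad |y_j|=-2,\qquad
 \delta z_a=s_a,\quad \delta y_j=\sum_at_{ja}z_a .
\]
We regard $s$ as a section of a trivial bundle $E$ of rank $r$, and $t$ as a bundle map on $E$. Then $ts=0$. Write $I=(s_1,\ldots,s_r)$ for the ideal of $X$ in $U$. Derivatives of maps and sections are always taken along the fibres over the base. For $x\in X$,
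\[
 T_x:=H^0(\bT_{\bX/B}|_x)=\ker ds_x,\qquad
 O_x:=H^1(\bT_{\bX/B}|_x)=\ker t_x/\im ds_x.
\]
The presentation is \emph{minimal} at $x$ if $ds_x=0$ and $t_x=0$.

\begin{lem}\label{lem:pres}
Suppose that $\bL_{\bX/B}$ has Tor-amplitude in $[-2,0]$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Every $x\in X$ has a presentation which is minimal at $x$.
\item Every morphism $\Specan A\to\Specan A'$ over $B$ is locally homotopic to one given by a holomorphic map $\phi:U\to U'$ over $B$ and a morphism of sheaves of cdgas $\phi^{-1}A'\to A$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is \cite[Proposition~4.1]{K}. It is stated there for smooth $B$, but the proof does not use smoothness. Functions whose differentials form a basis of $T_x^*$ define a morphism to $U$ which is a closed embedding on truncations near $x$. The fibre $\bL_{\bX/U}|_x$ lies in degrees $-1,-2$, and one kills it by attaching cells.

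For (ii), lift the coordinates of $U'$ from $H^0(A)$ to $\cO_U$. A lift of a morphism through a cell $e$ is a nullhomotopy of the image of $\delta e$ \cite[\S2.3]{K}. Locally it is represented by an element of $A$, which we take as the image of $e$.
\end{proof}

In particular, two presentations are locally related by a \emph{transition} $(\phi,\chi)$. Here $\phi$ extends the identity of $X$, and $\chi:E\to\phi^*E'$ satisfies $\chi s=\phi^*s'$. At each $x\in X$, the map $\chi$ sends $\ker t_x$ to $\ker t'_x$ and induces the identity of $O_x$.

\subsection{Forms and orientations}\label{ss:forms}

The algebra of relative forms on $A$ is freely generated over $\Omega^\bullet_{U/B}$ by $z_a$, $y_j$, $d_Bz_a$, $d_By_j$, of total degrees $-1,-2,0,-1$. Its differential is $D=\delta+d_B$, with $\delta d_B=-d_B\delta$.

On a small Stein presentation, a two-form of degree $-2$ is represented by an element $\omega_0$ of form degree $2$ and total degree $0$, with $\delta\omega_0=0$. Write
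\[
 \omega_0=\sum_{a,b}q_{ab}\,d_Bz_a\,d_Bz_b+(\text{terms involving }\Omega^1_{U/B}).
\]
The symmetric form $q$ on $E$ induces the intrinsic quadratic form $Q_x$ on $O_x$. The two-form is \emph{nondegenerate} if it identifies $\bT_{\bX/B}$ with $\bL_{\bX/B}[-2]$. Then Lemma~\ref{lem:pres} applies, $Q_x$ is nondegenerate, and
\begin{equation}\label{e:dim}
 d=2\dim_{\C}T_x-\dim_{\C}O_x .
\end{equation}

A \emph{closed} form is a series $\omega=\omega_0+\omega_1+\cdots$ with $D\omega=0$, where $\omega_i$ has form degree $i+2$ and total degree $0$. It is \emph{symplectic} if $\omega_0$ is nondegenerate. It is \emph{locally exact} if locally $\omega=D\beta$ for a series $\beta$ with terms of arbitrary form degrees.

An \emph{orientation} is a trivialisation of $\det\bL_{\bX/B}|_X$ compatible with the self-duality \cite[\S2.5]{K}. It orients each quadratic space $(O_x,Q_x)$. If $L\subset O_x$ is a maximal negative definite real subspace for $\re Q_x$, we orient $O_x/L$ by the image of an oriented orthonormal basis.

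We use the following fact from \cite[\S6.3]{BJ} and \cite[Proposition~6.7]{K}. Take a presentation minimal at some point, and a maximal negative subbundle $E^-$ for $\re q$ near that point. Then the orientations of the fibres of $E/E^-$ defined by the exact sequences
\begin{equation}\label{e:or}
 0\to T_x\to\C^n\xrightarrow{ds}E_x/E^-_x\to O_x/L_x\to0
\end{equation}
are continuous in $x\in X$. Here $L_x$ is the image of $E_x^-\cap\ker t_x$. This is linear algebra on the self-dual tangent complex, and does not involve closedness.

\subsection{Derived smooth manifolds}\label{ss:dman}

We need three facts.
\begin{enumerate}
\renewcommand{\labelenumi}{(D\arabic{enumi})}
\item A Kuranishi atlas with compatible submersions to a manifold $S$ defines a derived smooth manifold over $S$. Such atlases can be pulled back along smooth maps. In the relatively oriented case, pulling back along a path which is constant near its ends gives an oriented bordism, with collars, between the two fibres \cite[Theorem~3.9, Proposition~3.11, Corollary~3.12]{K}.
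\item An oriented derived smooth manifold whose underlying space is complex-analytic has a Borel--Moore virtual class. For a single chart $(V,F,\sigma)$, this is the Euler class of $F$ localised by $\sigma$. Suppose that an oriented bordism has a proper map to a complex-analytic space, constant along collars. Then the classes of its two ends have the same pushforward. If the bordism is compact, this holds in ordinary homology \cite[\S3.6, \S11.1]{K}.
\item A compact derived smooth manifold is equivalent to a single chart $(V,F,\sigma)$ with $V$ open in some $\RR^N$ \cite[\S4.4]{JoyceBook}.
\end{enumerate}

\section{The potential}\label{sec:potential}

From now on $\bX/B$ has a nondegenerate relative two-form of degree $-2$. On a presentation we put $h=q(s,s)$.

\subsection{Evaluation of forms}

Define a homomorphism $\ev$ of $\Omega^\bullet_{U/B}$-algebras, from the forms on $A$ to $\Omega^\bullet_{U/B}$, by
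\[
 z_a\mapsto0,\qquad y_j\mapsto0,\qquad d_Bz_a\mapsto-s_a,\qquad d_By_j\mapsto0.
\]
We have
\begin{align*}
 Dz_a&=s_a+d_Bz_a, & D(d_Bz_a)&=-d_Bs_a,\\
 Dy_j&=\textstyle\sum_at_{ja}z_a+d_By_j, &
 D(d_By_j)&=-\textstyle\sum_a(d_Bt_{ja}\,z_a+t_{ja}\,d_Bz_a).
\end{align*}
Since $ts=0$, it follows that $\ev\circ D=d_B\circ\ev$. An element of total degree $k$ and form degree $p$ is sent into $I^{p-k}\Omega^k_{U/B}$. As $\ev(\omega_0)=h$ and $D\omega_0=d_B\omega_0$, we obtain, \emph{without assuming closedness},
\begin{equation}\label{e:dh}
 d_Bh\in I^2\,\Omega^1_{U/B}.
\end{equation}

Below we often use the equality $\mathfrak a\hO_{U,x}\cap\cO_{U,x}=\mathfrak a$ for ideals $\mathfrak a\subset\cO_{U,x}$.

\begin{prop}\label{prop:potential}
Let $\omega$ be symplectic. For each $x\in X$ there is a canonical element $w_x$ in the maximal ideal of $\hO_{B,f(x)}$, compatible with base change, with the following properties.
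\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item In every presentation, $h-w_x\in I^3\hO_{U,x}$.
\item The element $w_x$ is constant on each connected component $C$ of a fibre. We denote it by $w_C$.
\item The form $\omega$ is locally exact if and only if $w_x=0$ for all $x$.
\item If $B$ is a manifold, then $X^{\mathrm{ex}}=\{x:w_x=0\}$ is open and closed in $X$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $w_N=\ev(\omega_0+\cdots+\omega_N)\in\cO(U)$. Since $D(\omega_0+\cdots+\omega_N)=d_B\omega_N$, we have
\begin{equation}\label{e:wN}
 w_0=h,\qquad w_{N+1}-w_N\in I^{N+3},\qquad d_Bw_N\in I^{N+2}\Omega^1_{U/B}.
\end{equation}
Thus $w_N$ has a limit $w_x$ in $\hO_{U,x}=\hO_{B,f(x)}[[x_1,\ldots,x_n]]$. The relative derivatives of $w_x$ vanish, so $w_x\in\hO_{B,f(x)}$, and (i) holds.

The map $\ev$ kills total degree $-1$. Hence adding a series $D\beta$ to $\omega$ does not change $w_x$. Also $\ev$ commutes with base change and with the morphisms of Lemma~\ref{lem:pres}(ii), as one sees on generators using $\chi s=\phi^*s'$. So $w_x$ is canonical and compatible with base change.

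For (ii), fix $u\in B$ and $k\ge1$, and take $N\ge k$. Regard $w_N$ modulo $\fm_u^k$ as a holomorphic map $U_u\to\cO_{B,u}/\fm_u^k$. At a point $x\in X_u$ the functions $s_a$, regarded in the same way, take values in $\fm_u$. By \eqref{e:wN}, our map has derivative zero at $x$, and its value there is $w_x$ modulo $\fm_u^k$. A holomorphic map is locally constant on the analytic set where its derivative vanishes. So $w_x$ modulo $\fm_u^k$ is constant on $C$ for every $k$.

For (iii), we have seen that exactness implies $w_x=0$. If $w_x=0$, then by \eqref{e:wN}
\begin{equation}\label{e:zero}
 w_N\in I^{N+3}\cO_{U,x}\quad\text{for all }N.
\end{equation}
If this holds for all $x$, then $\ev(\omega)=0$ in $\varprojlim\cO_U/I^N$. By \cite[Lemma~9.1(i)]{K}, $\ev$ is a quasi-isomorphism from the completed de Rham complex of $A$ to the $I$-adic completion of $\Omega^\bullet_{U/B}$. Hence $\omega$ is locally exact.

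For (iv), choose coordinates on the manifold $U$. For a multi-index $\alpha$ in all these coordinates, the restriction of $\partial^\alpha w_N$ to $X_{\mathrm{red}}\cap U$ is independent of $N\ge|\alpha|$. It is a holomorphic function, whose value at $x$ is $\alpha!$ times a Taylor coefficient of $w_x$. If $w_x=0$, then by \eqref{e:zero} each of these functions vanishes near $x$, and so on every irreducible component through $x$. Thus $X^{\mathrm{ex}}$ contains every irreducible component of $X\cap U$ which it meets.
\end{proof}

The series $w_C$ need not converge, and we shall never need it to.

\subsection{Nonnegative base changes}

A \emph{parameter space} is a Hausdorff second countable space $S$ with a sheaf of real functions, locally isomorphic to a closed subset of some $\RR^k$ with the restrictions of smooth functions. Examples are manifolds with boundary and closed subsets of complex-analytic spaces. A map on an open subset of $S\times\RR^N$ is \emph{smooth} if it locally has a smooth extension. Partitions of unity exist. By passing to extensions, one sees that the inverse function theorem and Hadamard's lemma hold in the $\RR^N$ directions.

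Fix a smooth map $g:S\to B$. Put $X_S=X\times_BS$, and $U_S=U\times_BS\subset S\times\C^n$ for a presentation $U$. For $y\in X_S$, we write $T_y,O_y,Q_y$ for the data at the image of $y$ in $X$. Consider all limits
\[
 e=\lim_{m\to\infty}\lambda_ms(v_m),\qquad \lambda_m\in\RR,\quad v_m\to y\text{ in }U_S.
\]
They lie in $\ker t_y$, since $ts=0$. Let $\fC_y\subset O_y$ be the set of their classes. Transitions in both directions show that $\fC_y$ is independent of the presentation. Note that
\begin{equation}\label{e:limit}
 Q_y([e])=\lim\lambda_m^2h(v_m).
\end{equation}

\begin{dfn}
The map $g$ is \emph{nonnegative} if $\re Q_y\ge0$ on $\fC_y$ for every $y\in X_S$.
\end{dfn}

If $g$ is nonnegative, so is its composite with any smooth map $S'\to S$.

\begin{lem}\label{lem:nonneg}
The following statements hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $S=B$ is a point, then $Q_y$ vanishes on $\fC_y$, whether or not the form is closed.
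\item In the situation of Theorem~\ref{thm:C}, the inclusion $B^+\to B$ is nonnegative.
\item Let $\omega$ be symplectic, let $B$ be a disc with coordinate $\tau$, and let $C$ be a connected component of $X_0$ with $w_C=c\tau^k+O(\tau^{k+1})$, where $c>0$. Then $C$ is open in $X$. For this open subspace, the inclusion of the ray $\{\tau\ge0\}$ is nonnegative.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{e:limit}, it suffices to show that for each $\epsilon>0$ we have $|h|\le\epsilon|s|^2$ near $y$. Suppose not. The curve selection lemma gives a real analytic arc $v(\tau)$ with $v(0)=y$, on which $|h|>\epsilon|s|^2$ for $\tau>0$. Then $s(v(\tau))$ is not identically zero, so it vanishes to a finite order $m$. By \eqref{e:dh}, the derivative of $h(v(\tau))$ is $O(\tau^{2m})$. Since $h(y)=0$, we get $h(v(\tau))=O(\tau^{2m+1})$, a contradiction.

(ii) We may replace $B$ by $B_{\mathrm{red}}$, whose completed local rings are reduced. Then $w_x=W$, so $h-W\in I^3$. Hence $\re h\ge-\mathrm{const}\cdot|s|^3$ over $B^+$, locally, and we apply \eqref{e:limit}.

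(iii) At $x\in C$ we have $w_C\in I^2\hO_{U,x}$, and so $\tau^k\in I^2$. Thus $X$ lies over $\tau=0$ near $x$, and $C$ is open. Also
\[
 h-c\tau^k\in I^3+(\tau^{k+1})\subset I^3+\tau I^2.
\]
For $\tau\ge0$ this gives $\re h\ge-\mathrm{const}\cdot(|s|+\tau)|s|^2$ near $x$. Both $s$ and $\tau$ vanish at $x$, so \eqref{e:limit} applies again.
\end{proof}

\begin{rem}\label{rem:BJ}
Theorem~3.7(c) of \cite{BJ} concerns a real subbundle $E^-\subset E$ such that, among other conditions, $E_x^-\cap\ker t_x$ maps injectively onto a negative definite subspace of $O_x$ at each zero $x$ of $s$. It asserts that $s$ and its image in $E/E^-$ have the same zeros near $s^{-1}(0)$. If this failed, a limit of the vectors $s(v_m)/|s(v_m)|\in E^-$ would give an element of $\fC_x$ on which $\re Q_x<0$. By Lemma~\ref{lem:nonneg}(i), the assertion therefore holds for forms which are not closed.
\end{rem}

\section{Construction of real charts}\label{sec:charts}

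In this section $\bX/B$ is oriented and $g:S\to B$ is nonnegative. The orientation is used only to orient the charts.

\subsection{Embeddings and frames}\label{ss:frames}

On a presentation, let $\mathcal C$ be the sheaf of smooth functions on $U_S$ modulo the real and imaginary parts of the $s_a$. Transition maps $\phi$ are unique modulo $I$. By Hadamard's lemma, these sheaves therefore glue to a sheaf $\mathcal C$ on $X_S$.

Let $Y\subset X_S$ be open. A tuple $\iota\in\mathcal C(Y)^N$ defines a map $Y\to S\times\RR^N$ and linear maps $d\iota:T_y\to\RR^N$. We call $\iota$ an \emph{embedding} if the former is a homeomorphism onto its image and the latter are injective. We then identify $Y$ and $T_y$ with their images. We always take $N$ even, and orient $\RR^N$ as $\C^{N/2}$.

Choose a locally finite cover by presentations, with fibre coordinates $x^{(i)}$ and cutoff functions $\rho_i$. Any finite collection of the tuples $(\rho_i,\rho_ix^{(i)})$ is an embedding where one of its $\rho_i$ is positive. So every relatively compact $Y$ has an embedding. If $X$ has bounded embedding dimension, then $X_S$ itself has one. Indeed, $X$ then has a locally finite cover by finitely many families of disjoint presentations with bounded $n$, and we add up the tuples $(\rho_i,i\rho_i,\rho_ix^{(i)})$ within each family.

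Fix an embedding $\iota$. A \emph{frame} is a presentation together with a diffeomorphism $\Psi$ over $S$, from an open subset of $U_S\times\RR^k$ to an open subset of $S\times\RR^N$, such that $\Psi|_{U_S\times0}$ represents $\iota$. Frames exist near each $y\in Y$: on a presentation minimal at $y$, any representative of $\iota$ is a fibrewise immersion at $y$. Write $\nu$ for the coordinate on $\RR^k$. On the image of $\Psi$ put
\[
 \tE=E\oplus\RR^k,\qquad \ts=(s,\nu),\qquad
 K_y=\ker t_y\oplus\RR^k,\qquad J_y=\im d\ts_y .
\]
We take frames so small that $\ts$ vanishes exactly on $Y$. We have $\ker d\ts_y=T_y$ and $K_y/J_y=O_y$. The union $K$ of the $K_y$ is closed in $\tE|_Y$. On $K$ we have the function $\fq(e)=\re Q_y([e])$. It is continuous, being the restriction of $\re q$.

\begin{lem}\label{lem:frames}
Two frames are locally related by a smooth bundle map $\kappa:\tE\to\tE'$ with $\kappa\ts=\ts{}'$, which maps $K$ to $K'$ and induces the identity on each $O_y$.
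\end{lem}

\begin{proof}
Choose a transition $(\phi,\chi)$. Both $\Psi(v,0)$ and $\Psi'(\phi(v),0)$ represent $\iota$. Hence $\Psi(v,\nu)-\Psi'(\phi(v),0)=\Lambda\ts$ for a smooth bundle map $\Lambda:\tE\to\RR^N$. Hadamard's lemma gives $\ts{}'=(\chi s,0)+G\Lambda\ts$, where $G$ is smooth and equals $d\ts{}'$ along $Y$. Take $\kappa=(\chi\oplus0)+G\Lambda$. Along $Y$ the second summand takes values in $J'_y$.
\end{proof}

\subsection{Real charts}

\begin{dfn}\label{def:chart}
A \emph{real chart} on $Y$, with embedding $\iota$, consists of an open neighbourhood $V$ of $Y$ in $S\times\RR^N$, a smooth real vector bundle $F$ of rank $N-d$ on $V$, a smooth section $\sigma$ vanishing on $Y$, and real linear maps $p_y:O_y\to\coker d\sigma_y$ for $y\in Y$. We require the following.
\begin{enumerate}
\renewcommand{\labelenumi}{(R\arabic{enumi})}
\item In a frame near each point there is a \emph{symbol}. This is a continuous fibrewise linear map $\pi:K\to F|_Y$ which induces the maps $p_y$, and such that $\lambda_m\sigma(v_m)\to\pi(e)$ whenever $v_m\to y\in Y$ and $\lambda_m\ts(v_m)\to e$.
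\item $\ker d\sigma_y=T_y$, and $\ker p_y$ is negative definite for $\re Q_y$.
\end{enumerate}
We only retain the germ of these data along $Y$.
\end{dfn}

By Lemma~\ref{lem:frames}, symbols then exist locally in every frame. Difference quotients show that $\pi\circ d\ts_y=d\sigma_y$. Consequently (R2) is equivalent to
\begin{equation}\label{e:R2}
 \pi(e)\ne0\quad\text{for all }0\ne e\in K_y\text{ with }\fq(e)\ge0.
\end{equation}

By \eqref{e:dim}, $\coker d\sigma_y$ has real dimension $\dim_{\C}O_y$. So $p_y$ is surjective and its kernel is maximal negative. We orient $F_y$ by the exact sequence
\begin{equation}\label{e:or2}
 0\to T_y\to\RR^N\xrightarrow{d\sigma}F_y\to O_y/\ker p_y\to0.
\end{equation}

\begin{lem}\label{lem:zeros}
After shrinking $V$, we have $\sigma^{-1}(0)=Y$.
\end{lem}

\begin{proof}
Otherwise there are zeros $v_m\notin Y$ converging to some $y\in Y$. A subsequence of $\ts(v_m)/|\ts(v_m)|$ converges to a vector $e\ne0$ in $K_y$, with $[e]\in\fC_y$ and $\pi(e)=0$. Since $g$ is nonnegative, this contradicts \eqref{e:R2}.
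\end{proof}

This is the only use of nonnegativity in the construction.

Real charts can be restricted to open subsets and pulled back along smooth maps $S'\to S$. There are two further constructions.

\emph{Standard charts.} Take a frame whose presentation is minimal at $y$, and a maximal negative subbundle $E^-\subset E$ near $y$. Put $F=\tE/E^-$, let $\sigma$ be the image of $\ts$, and let $\pi$ be the quotient map. The rank of $F$ is $r+k=N-d$, and \eqref{e:R2} holds. So this is a real chart near $y$.

\emph{Stabilisation.} Let $\iota'\in\mathcal C(Y)^{N'}$. Using frames and a partition of unity, choose a smooth map $\mu:V\to\RR^{N'}$ with $\mu\circ\iota=\iota'$ in $\mathcal C$. Then
\[
 \bigl(V\times\RR^{N'},\ F\oplus\RR^{N'},\ (\sigma(v),v'-\mu(v)),\ p\bigr)
\]
is a real chart with embedding $(\iota,\iota')$. Indeed, we may adjoin $v'-\mu(v)$ to the coordinates $\nu$ of a frame. The same change of coordinates identifies this chart with the product of the original one and $(\RR^{N'},\RR^{N'},\mathrm{id})$.

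\subsection{Interpolation}

\begin{lem}\label{lem:interp}
Let $(F_i,\sigma_i,p_i)$, $i=0,1$, be real charts on $Y$ with the same embedding. There is a smooth isomorphism $a:F_0\to F_1$ near $Y$, preserving the orientations \eqref{e:or2}, with the following property. For every smooth function $\rho$ with values in $[0,1]$, the section
\[
 \sigma_\rho=(1-\rho)\,a\sigma_0+\rho\,\sigma_1
\]
of $F_1$ belongs to a real chart. This chart agrees with the $i$th chart where $\rho$ is locally equal to $i$.
\end{lem}

\begin{proof}
\emph{Step 1.} Put
\[
 H_y=\{(v,o)\in F_{0,y}\oplus O_y:[v]=p_0(o)\text{ in }\coker d\sigma_0\}.
\]
A symbol $\pi_0$ of the chart $0$ gives a map $j=(\pi_0,[\,\cdot\,]):K_y\to H_y$. It is an isomorphism, because $\pi_0$ maps $J_y$ isomorphically onto $\im d\sigma_0$.

Let $\pi_0'$ be another symbol in the same frame, with associated map $j'$, and put $\psi=j^{-1}j'$. Then $\psi$ induces the identity on $O_y$, and it fixes the limits $e$ occurring in (R1). We claim that $\psi:K\to K$ is continuous.

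Let $e_m\to e\in K_y$, and put $b_m=\psi e_m-e_m$ and $b=\psi e-e\in J_y$. Then $\fq(b_m)=0$, and
\[
 \pi_0(b_m)=\pi_0'(e_m)-\pi_0(e_m)\longrightarrow\pi_0(b).
\]
The $b_m$ are bounded, since otherwise a limit of $b_m/|b_m|$ would violate \eqref{e:R2}. If $b'$ is a limit point of the $b_m$, then $\fq(b'-b)=\fq(b')=0$ and $\pi_0(b'-b)=0$. So $b'=b$ by \eqref{e:R2}, which proves the claim.

\emph{Step 2.} There are linear maps $\theta_y:H_y\to F_{1,y}$, for all $y\in Y$, such that $\theta j$ is a symbol of the chart $1$ for every frame and every choice of $\pi_0$.

Locally, choose symbols $\pi_0,\pi_1$ in one frame and put $\theta=\pi_1j^{-1}$. For another choice $\pi'_0$ in this frame, $\theta j'=\pi_1\psi$ is a symbol by Step~1. In another frame, first transport both symbols by Lemma~\ref{lem:frames}, and then use Step~1 again. A convex combination of symbols with continuous coefficients is a symbol. Hence the local maps $\theta$ can be patched by a partition of unity.

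\emph{Step 3.} We construct a smooth bilinear pairing $\beta$ between $F_0$ and $F_1$ near $Y$ such that
\begin{equation}\label{e:beta}
 \beta\bigl(v,\theta(v,o)\bigr)>0\quad\text{for all }0\ne(v,o)\in H_y\text{ with }\re Q_y(o)\ge0.
\end{equation}
In a frame, with $\pi_1=\theta j$, this says that $\beta(\pi_0e,\pi_1e)>0$ for all unit vectors $e\in K_y$ with $\fq(e)\ge0$. The condition is convex in $\beta$. It is open in $y$, since $K$ is closed and $\pi_0,\pi_1,\fq$ are continuous. So it suffices to find $\beta$ at a single point $y$.

The maps $\pi_i:K_y\to F_{i,y}$ are surjective, and their kernels $L_i$ are maximal negative for $\fq$. Let $P$ be the orthogonal complement of $L_0$. Then $K_y=P\oplus L_0$ and $\fq|_P\ge0$. So $L_1$ is the graph of a map $\Gamma:L_0\to P$ with $\fq(\Gamma l)<-\fq(l)$ for $l\ne0$. Slightly increasing $\fq|_P$, we obtain a Euclidean norm on $P$ with
\[
 |v|^2\ge\fq(v),\qquad |\Gamma l|^2<-\fq(l)\quad(l\ne0).
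\]
Identify $F_{i,y}$ with $P$ by $\pi_i|_P$, and let $\beta$ be the scalar product. If $e=v+l\ne0$ and $\fq(e)\ge0$, then $|v|>|\Gamma l|$. Hence $\beta(\pi_0e,\pi_1e)=\langle v,v-\Gamma l\rangle>0$, as required.

\emph{Step 4.} Any $\beta$ satisfying \eqref{e:beta} is nondegenerate along $Y$, as one sees by restricting to $P$. Choose a metric on $F_1$ and define $a$ by $\langle av,v'\rangle=\beta(v,v')$. The maps
\[
 H_y\to F_{1,y},\qquad (v,o)\mapsto(1-\rho)av+\rho\,\theta(v,o),
\]
induce maps $p_\rho:O_y\to\coker d\sigma_\rho$. In a frame they give the symbol $\pi_\rho=(1-\rho)a\pi_0+\rho\pi_1$. By \eqref{e:beta}, we have $\langle\pi_\rho e,\pi_1e\rangle>0$ when $e\ne0$ and $\fq(e)\ge0$. This proves \eqref{e:R2}.

Finally, fix $y$ and let $\rho$ run through the constants in $[0,1]$. The sequences \eqref{e:or2} vary continuously and have constant ranks, so they all define the same orientation of $F_{1,y}$. Thus $a$ preserves orientations.
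\end{proof}

For a standard chart the orientations \eqref{e:or2} are continuous, by \eqref{e:or}. Lemma~\ref{lem:interp} shows that they are continuous for every real chart. So $F$ is oriented near $Y$.

\begin{prop}\label{prop:extend}
Let $\iota$ be an embedding of $Y$ and let $Z\subset Y$ be closed, possibly empty. A real chart given near $Z$, with embedding $\iota$, agrees on a smaller neighbourhood of $Z$ with a real chart on $Y$.
\end{prop}

\begin{proof}
Choose a locally finite open cover $Y_1,Y_2,\ldots$ of $Y$ by domains of standard charts. Suppose that we have a real chart on an open set $Y'\supset Z$. Apply Lemma~\ref{lem:interp} on $Y'\cap Y_j$, and glue the two bundles by $a$. Choose $\rho$ equal to $0$ near $Z\cup(Y'\setminus Y_j)$ and to $1$ near $Y_j\setminus Y'$. Then $\sigma_\rho$ defines a real chart on $Y'\cup Y_j$, unchanged near $Z$ and outside $Y_j$.

Do this for $j=1,2,\ldots$ in turn. Near each point the process stops after finitely many steps. By paracompactness, the resulting germ along $Y$ is represented on a neighbourhood of $Y$.
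\end{proof}

\section{Independence of choices and virtual classes}\label{sec:classes}

\subsection{The general construction}

\begin{thm}\label{thm:general}
Let $\bX/B$ have an oriented nondegenerate relative two-form of degree $-2$, and let $g:S\to B$ be nonnegative.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $S$ is a manifold, then $X_S$ underlies a relatively oriented derived smooth manifold $M_S\to S$ of virtual dimension $d+\dim S$. Any two choices are joined by a relatively oriented bordism over $S$ with underlying space $X_S\times[0,1]$. The pullback of $M_S$ to a manifold $S'\to S$ is a possible choice of $M_{S'}$.
\item If $X$ has bounded embedding dimension, there is a canonical class in $H_d^{\rel}(X_S/S;\ZZ)$. It is compatible with base change and with restriction to open subsets.
\end{enumerate}
\end{thm}

\begin{proof}
We start with (ii). By Proposition~\ref{prop:extend}, there is a real chart on $Y=X_S$. By Lemma~\ref{lem:zeros}, the pullback of the Thom class of $F$ along $\sigma$ is an element of
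\[
 H^{N-d}_Y(V;\ZZ)=H^{\rel}_d(Y/S;\ZZ).
\]
It is compatible with base change and restriction. It is unchanged by stabilisation, since Thom classes are multiplicative.

Given two charts, with embeddings $\iota,\iota'$, stabilise both so that they have the embedding $(\iota,\iota')$. Pull them back to $S\times[0,1]$, and apply Lemma~\ref{lem:interp} with $\rho$ the second coordinate. By Lemma~\ref{lem:zeros} and compactness of $[0,1]$, there is a neighbourhood $V'$ of $Y$ such that $\sigma_\rho$ vanishes in $V'\times[0,1]$ only on $Y\times[0,1]$. The two classes agree by homotopy invariance.

If $X_S$ has an embedding, the same argument proves (i), by (D1). In general we use an exhaustion. Choose closed sets $Z_j\subset\operatorname{int}Z_{j+1}$ with union $X_S$. Choose a sequence $\iota$ of sections of $\mathcal C$ with locally finite supports, and increasing even integers $N_j$, such that near $Z_j$ the first $N_j$ terms form an embedding and the others vanish. By \S\ref{ss:frames}, this is possible with compact $Z_j$.

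A \emph{tower} is a sequence of real charts $\cV_j$ near $Z_j$, for these embeddings, together with identifications near $Z_j$ of $\cV_{j+1}$ with the stabilisation of $\cV_j$ by $\mu=0$. Towers exist, by induction and Proposition~\ref{prop:extend}. The restrictions of $\cV_j$ to $(\operatorname{int}Z_j)\setminus Z_{j-2}$ form a relatively oriented Kuranishi atlas without triple overlaps, whose coordinate changes are the projections. This defines $M_S$. Towers pull back to towers, which proves the last assertion of (i).

It remains to compare two towers. Passing to a subsequence, shrinking the $Z_j$, and increasing the $N_j$ only replace charts by restrictions and stabilisations, compatibly with the projections. They do not change $M_S$ up to equivalence. So we may assume that the towers have the same compact $Z_j$.

We may also stabilise a tower by the sequence $\iota'$ of the other tower. To do so, choose the maps $\mu_j$ inductively by partitions of unity, so that near $Z_j$ the map $\mu_{j+1}$ is the pullback of $(\mu_j,0)$. This does not change $M_S$ either. So we may assume that the towers $\cV_j,\cV'_j$ have the same embeddings.

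Now construct a tower over $S\times\RR$, for the sets $Z_j\times\RR$. We require its $j$th chart to be the pullback of $\cV_j$ near $Z_j\times(-\infty,0]$, the pullback of $\cV'_j$ near $Z_j\times[1,\infty)$, and the stabilisation of the previous chart near $Z_{j-1}\times\RR$. By induction these requirements agree on overlaps, so Proposition~\ref{prop:extend} applies. Pulling back to $S\times[0,1]$ gives the bordism.
\end{proof}

\subsection{Comparison}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Existence and uniqueness follow from Lemma~\ref{lem:nonneg}(i), Theorem~\ref{thm:general}(i) and (D2).

Suppose that $X$ is compact and the form is symplectic. Recall the atlas of \cite[\S\S5--6]{K}. There are cell algebras $P_J$, with data $(V_J,E_J,s_J,t_J)$, and morphisms from open subspaces of $\bX$ to $\Specan P_J$. These identify the truncations and the spaces $T_x,O_x$ \cite[Proposition~5.2, Lemma~5.4]{K}. The charts are $(U_J,E_J/E_J^-,s_J^+)$. Their tangent and obstruction spaces are $T_x$ and $O_x/L_x$, with $L_x$ maximal negative. The coordinate changes preserve these identifications \cite[Lemma~6.4]{K}, and are induced by holomorphic maps extending the identity of $X$.

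By (D3), the resulting derived manifold is equivalent to a single chart $(V,F,\sigma)$, and we may take $N$ even. So there are coordinate changes $(\phi_J,\chi_J)$ from the charts above to $(V,F,\sigma)$, compatible up to $2$-isomorphism. We show that $(V,F,\sigma)$ is a real chart.

On overlaps the $\phi_J$ agree modulo $s_J^+$, and hence modulo $s_J$. So they define a tuple $\iota\in\mathcal C(X)^N$. It is an embedding, with image $\sigma^{-1}(0)$ and with $T_x=\ker d\sigma_x$. The maps $p_x:O_x\to O_x/L_x\cong\coker d\sigma_x$ are independent of $J$, and (R2) holds.

For (R1), take a presentation $U$ minimal at $x$. Represent its morphism to $\Specan P_J$ as in Lemma~\ref{lem:pres}(ii), and compose with the quotient by $E_J^-$ and with $(\phi_J,\chi_J)$. We get a representative $\phi:U\to V$ of $\iota$ and a smooth map $\chi:E\to\phi^*F$ inducing $p$, with $\phi^*\sigma=\chi s+O(|s|^2)$. In a frame extending $\phi$,
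\[
 \sigma=\chi s+(\partial_\nu\sigma)|_{\nu=0}\,\nu+O(|\ts|^2).
\]
Thus $(\chi,\partial_\nu\sigma)$ is a symbol. The orientation of \cite[Proposition~6.7]{K} is defined by the rule \eqref{e:or2}, so the two classes agree.
\end{proof}

The same argument applies to the atlas of Borisov and Joyce for an algebraic $\bX$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The potentials lie in the maximal ideals, so $W$ vanishes on $f(X)$. Lemma~\ref{lem:nonneg}(ii) and Theorem~\ref{thm:general} give (i) and the class in (ii).

Factor $f$ as $X\xrightarrow{f_+}B^+\xrightarrow{k}B$. The class is a morphism $\ZZ_X[d]\to f_+^!\ZZ_{B^+}$. For a complex of sheaves $\mathcal F$ on $B$, it gives
\[
 f^*\Phi_W\mathcal F[d]=f_+^*k^!\mathcal F[d]\longrightarrow
 f_+^!\ZZ_{B^+}\otimes^{\mathbf L}f_+^*k^!\mathcal F\longrightarrow
 f_+^!k^!\mathcal F=f^!\mathcal F.\qedhere
\]
\end{proof}

\section{Deformation invariance}\label{sec:invariance}

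\begin{lem}\label{lem:arc}
Let $w$ be an element of the maximal ideal of $\hO_{B,u}$ which is not nilpotent. There is a holomorphic map $\alpha:(\Delta,0)\to(B,u)$ from a disc with $\alpha^*w\ne0$.
\end{lem}

\begin{proof}
Let $\mathfrak p$ be maximal among the prime ideals not containing $w$. Then $\hO_{B,u}/\mathfrak p$ is a complete Noetherian local domain which becomes a field on inverting the nonunit $w$. So it has dimension one, and its normalisation is $\C[[\tau]]$. This gives a formal arc along which $w$ has a finite order $k$.

By Artin's theorem \cite{Artin}, a formal solution of analytic equations can be approximated to any order by a convergent one. So some holomorphic arc $\alpha$ in $B$ agrees with the formal arc modulo $\tau^{k+1}$. Then $\alpha^*w$ also has order $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(i) Base change along the arc of Lemma~\ref{lem:arc} does not change the fibre. So we may assume that $B$ is the unit disc and $w_C=c\tau^k+O(\tau^{k+1})$ with $c\ne0$. After rotating the disc, $c>0$. By Lemma~\ref{lem:nonneg}(iii), we may replace $\bX$ by the open subspace with underlying set $C$.

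Choose a smooth function $g:\RR\to[0,1)$ with zero set $(-\infty,\frac12]$. It is nonnegative as a map to $B$, by the same lemma. Theorem~\ref{thm:general}(i) gives a derived smooth manifold over $\RR$ with underlying space $C\times(-\infty,\frac12]$. Its fibre over $0$ is a derived smooth manifold for $C\subset X_0$, and its fibre over $1$ is empty. By (D1), we get an oriented null-bordism of the former. The underlying space of this bordism is closed in $C\times[0,1]$, so it is proper over $C$. Now apply (D2).

(ii) By resolution of singularities, two points of a connected complex-analytic space are joined by a finite chain of holomorphic discs. So it suffices to compare the fibres over $\alpha(\tau_0)$ and $\alpha(\tau_1)$ for a holomorphic map $\alpha:\Delta\to B$.

By Proposition~\ref{prop:potential}(iv), $X\times_B\Delta$ is a disjoint union $X^{\mathrm{ex}}\amalg X'$ of two open subspaces. The potentials on $X'$ are nonzero elements of $\C[[\tau]]$. By the proof of (i), each fibre of $X'$ has a null-bordism which is proper over that fibre.

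On $X^{\mathrm{ex}}$, every smooth map to $\Delta$ is nonnegative, by Lemma~\ref{lem:nonneg}(ii) with $W=0$. So a path from $\tau_0$ to $\tau_1$ gives an oriented bordism between the two fibres of $X^{\mathrm{ex}}$. Its underlying space is closed in $X\times[0,1]$.

Take the disjoint union of this bordism and the two null-bordisms. We obtain an oriented bordism between the full fibres, with a proper map to $X$. It is compact if $f$ is proper. The assertions follow from (D2).

(iii) Combine (i) with Proposition~\ref{prop:potential}(iii) and (iv). Here $\hO_{B,u}$ has no nonzero nilpotents.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
By triangulation, $C$ has arbitrarily small open neighbourhoods $X'$ in $X$ which deformation retract onto $C$ and meet $X_u$ only in $C$. The orientation extends to $X'$.

Choose a compact neighbourhood $Z\subset X'$ of $C$, and a connected open neighbourhood $B'$ of $u$ disjoint from $f(\partial Z)$. Then $X''=Z\cap f^{-1}(B')$ is open in $X$ and proper over $B'$. It retracts onto $C$, so the class of $C$ is nonzero in $H_d(X'';\ZZ)$. By Theorem~\ref{thm:B}(ii), no fibre of $X''\to B'$ is empty.
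\end{proof}

\section{Necessity of closedness}\label{sec:example}

We prove Theorem~\ref{thm:D}. We start with a shifted cotangent bundle supported on a curve, and add a term to its form which is not closed. We then cut the curve along a circle and reglue by a reflection. This changes the parity of the virtual count, but destroys orientability. A second factor restores the orientation.

Throughout, $B=\C$ with coordinate $b$, and we write $d$ for $d_B$ in formulas for forms.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
\emph{Step 1: the curve.}
Let $F_1,F_2\in\C[\xi]$ have degree $10$, with $20$ distinct nonzero roots in total. Let $\Sigma$ be the compact Riemann surface of $\sqrt{F_1F_2}$. The function $\xi$ on $\Sigma$ has a reduced divisor of zeros $P_0$ and a reduced divisor of poles $P$.

Adjoining $\sqrt{F_1}$ gives an unramified double cover of $\Sigma$. Let $\varepsilon$ be the corresponding line bundle. A section of $\varepsilon(4P)$ has the form $G_1\sqrt{F_1}+G_2\sqrt{F_2}$, with $G_i\in\C[\xi]$, and grows at most like $\xi^4$ on all branches. It is therefore zero. Since $P_0+3P\sim4P$, Serre duality gives
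\begin{equation}\label{e:H1}
 H^1\bigl(\Sigma,\Omega^1_\Sigma\otimes\varepsilon(-P_0-3P)\bigr)=0.
\end{equation}

Choose an embedded circle $\gamma\subset\Sigma\setminus(P_0\cup P)$ which is Poincar\'e dual modulo $2$ to the double cover. Moving $\gamma$ across a zero of $\xi$ if necessary, we may assume that $\xi$ has \emph{odd} winding number along $\gamma$.

Let $\mathcal N$ be a thin annulus around $\gamma$. Let $\Sigma'\to\Sigma$ be the surface obtained by cutting along $\gamma$ and extending both ends, so that it contains two copies $\mathcal N_\pm$ of $\mathcal N$. Gluing $\cO_{\Sigma'}$ along them with the sign $-1$ gives $\varepsilon$. By \eqref{e:H1} and Mayer--Vietoris, there is a holomorphic one-form $a$ on $\Sigma'$, vanishing on $P_0+3P$, with
\begin{equation}\label{e:a}
 a|_{\mathcal N_+}+a|_{\mathcal N_-}=-4\,d\xi/\xi.
\end{equation}

\emph{Step 2: a family supported on $\Sigma$.}
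Let $x$ be the canonical section of $\cO(P)$, and let $v$ be the tautological section on the total space of $\cO(-P)$. Consider the local complete intersection
\[
 Z=\{xv=b,\ v^2=0\}\subset\operatorname{Tot}\cO(-P)\times B,
\]
with ideal $I$. Its reduction is $\Sigma$, lying over $b=0$. The function
\[
 H=\xi x^3(4bv^3-3xv^4)=\xi x^3\bigl(xv^4-4(xv-b)v^3\bigr)
\]
lies in $I^2$. In a local trivialisation $\xi x^3$ is holomorphic, and
\[
 d(4bv^3-3xv^4)=-12v^2(xv-b)\,dv-3v^4\,dx.
\]
So the coefficients of $dH$ lie in $I^2$ as well. Hence $H$ defines a section of
\[
 \ker\bigl(I^2/I^3\to I/I^2\otimes\Omega^1\bigr)=\mathcal H^{-2}\bigl(\textstyle\bigwedge^2\bL_{Z/B}\bigr).
\]
This is the lowest cohomology sheaf, so we obtain a two-form $\eta$ of degree $-2$ on $Z/B$.

Let $\bY=T^*[-2](Z/B)$, with its Liouville form $\lambda$ and its oriented symplectic form $\omega_{\can}$. Its truncation is $Z$, and its relative virtual dimension is $0$.

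Over $\Sigma^\circ=\Sigma\setminus P$ we can eliminate $v=b/x$. Then $Z=\Sigma^\circ\times\{b^2=0\}$ and $H=\xi b^4$. So over $\Sigma^\circ$ we have
\[
 \bY=T^*[-2]\Sigma^\circ\times\Specan\cO_B[z_1,z_2],\qquad \delta z_1=b^2,\quad\delta z_2=0.
\]
After rescaling $z_2$ by a constant,
\[
 \omega_{\can}+\eta=\omega_{\Sigma^\circ}+2\,dz_1\,dz_2+\xi\,dz_1^2,
\]
where $\omega_{\Sigma^\circ}$ is the canonical form of the first factor. On the pullback of $\bY$ to $\Sigma'\setminus P$ put
\[
 \omega_a=\omega_{\can}+\eta+a\,z_2\bigl(dz_1+\xi^{-1}dz_2\bigr).
\]
This is regular at $P_0$, where $a$ vanishes.

It also extends across $P$. The term $a\,z_2\,dz_1$ is a constant multiple of $a\lambda$. For the other term, regard $z_2$ as a section of $\mathcal H^1(\bT_{Z/B})$, dual to the equation $b^2$. Then $\zeta=x^2z_2$ is dual to the equation $v^2=b^2/x^2$, so it extends across $P$. Since $z_2^2=0$,
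\[
 \xi^{-1}a\,z_2\,dz_2=\frac{a}{\xi x^4}\,\zeta\,d\zeta,
\]
and $a/(\xi x^4)$ is holomorphic at $P$. By Mayer--Vietoris we obtain a two-form $\omega_a$ over all of $\Sigma'$.

The forms $\omega_{\can}+c\eta$, for $c\in\C$, are nondegenerate, since $\eta$ is pulled back from $Z$ and so changes the pairing by a triangular matrix. They inherit the orientation of $\omega_{\can}$. Both $\lambda$ and $\zeta$ vanish on the zero section $Z$. Hence $\omega_a$ is nondegenerate and has the same forms $Q_y$ as $\omega_{\can}+\eta$.

\emph{Step 3: regluing.}
Over $\mathcal N$, define an involution $R$ of $\bY$ by
\[
 R^*z_1=z_1+2\xi^{-1}z_2,\qquad R^*z_2=-z_2.
\]
It acts as a reflection on the obstruction spaces, so it reverses the orientation. Using $z_2^2=0$, we compute
\begin{align*}
 R^*(2\,dz_1dz_2+\xi\,dz_1^2)&=2\,dz_1dz_2+\xi\,dz_1^2-4\frac{d\xi}{\xi}\,z_2(dz_1+\xi^{-1}dz_2),\\
 R^*\bigl(z_2(dz_1+\xi^{-1}dz_2)\bigr)&=-z_2(dz_1+\xi^{-1}dz_2).
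\end{align*}
By \eqref{e:a}, $R$ identifies the restrictions of $\omega_a$ to $\mathcal N_+$ and $\mathcal N_-$. Gluing by $R$, we get a space $\bY^\gamma$ with truncation $Z$ and with a nondegenerate relative two-form.

Let $A=\mathcal E\times\mathcal E$ for an elliptic curve $\mathcal E$, let $L$ be the Poincar\'e bundle, and let $\vartheta=(1,-1)$. Then $\vartheta^*L\cong L^{-1}$. Let $\boldsymbol A$ be the symplectic zero locus of the zero section of the quadratic bundle $L\oplus L^{-1}$ \cite[Example~B]{Park}. It is $(-2)$-shifted symplectic of virtual dimension $2$, with truncation $A$ and obstruction bundle $L\oplus L^{-1}$. Its virtual class is $\pm c_1(L)\cap[A]$.

The map $\vartheta$ lifts to an isometry of $L\oplus L^{-1}$ exchanging the summands. So it lifts to an automorphism of $\boldsymbol A$ which preserves the form and reverses the orientation.

Define $\bX$ by gluing the two ends of $\bY|_{\Sigma'}\times\boldsymbol A$ by $R\times\vartheta$. It has an oriented nondegenerate relative two-form and relative virtual dimension $2$. Its underlying space is an $A$-bundle over $\Sigma$. In particular, it is compact and lies over $b=0$.

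\emph{Step 4: the parity of $\bY^\gamma_0$.}
The degree of the virtual class of $(\bY_0,\omega_{\can})$ is zero by Theorem~\ref{thm:B}(ii), since the other fibres of $\bY$ are empty. Consider the constant family $\bY_0\times\C$, with the forms $\omega_{\can}+c\eta$. Its cones $\fC_y$ are those of $\bY_0$, and they are isotropic for every $c$ by Lemma~\ref{lem:nonneg}(i). By Theorem~\ref{thm:general}, the degree for $\omega_{\can}+\eta$ is also zero.

Over $\mathcal N$, the truncation of $\bY_0$ is smooth. Its obstruction bundle is $E=\C^2$, with the form $\xi z_1^2+2z_1z_2$. Passing to a tubular neighbourhood of $\mathcal N$ in $\RR^N$, and adding the normal bundle with its tautological section, turns $(\mathcal N,E/E^-,0)$ into a real chart. Shrink $\mathcal N$ slightly, and extend this to a real chart for $(\bY_0,\omega_{\can}+\eta)$ by Proposition~\ref{prop:extend}. Real charts depend on the two-form only through the forms $Q_y$. So we obtain a real chart for $\bY_0^\gamma$ by regluing $E$ along $\gamma$ by $R$ and interpolating between the negative subbundles inside $\mathcal N$.

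The section $e=(0,1)$ of $E$ is isotropic. Its image in $E/E^-$ is therefore nowhere zero, for every choice of $E^-$. Perturb the first chart transversally, using a small multiple of $e$ over $\mathcal N$. It then has an even number of zeros, all outside $\mathcal N$.

Use the same perturbation for $\bY^\gamma_0$ outside $\mathcal N$. The signed number of additional zeros in $\mathcal N$ is the winding number of $Re$ relative to $e$ in $E/E^-$. Let $e'$ be the isotropic section with $q(e,e')=1$. Then
\[
 Re=(2/\xi,-1)=(2/\xi)\,e'.
\]
For a suitable $E^-$, the map $ce+c'e'\mapsto c+\overline{c'}$ identifies $E/E^-$ with $\C$. It sends $e$ to $1$ and $Re$ to $2/\overline\xi$. So the winding number is odd, and the perturbed chart for $\bY_0^\gamma$ has an odd number of zeros.

\emph{Step 5: the class of $\bX_0$.}
Take the product of the chart for $\bY^\gamma_0$ with $(A,L,0)$, twisted by $\vartheta$ along $\gamma$. Here $L$ is identified with the quotient of $L\oplus L^{-1}$ by a maximal negative subbundle. After passing to a tubular neighbourhood, this is a real chart for $\bX_0$, since (R1) and (R2) are local and are preserved by products. By Step~4, $[\bX_0]^{\vir}$ is a sum of an odd number of terms $\pm i_*(c_1(L)\cap[A])$, where $i:A\to X$ is the inclusion of a fibre.

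The monodromy $\vartheta$ changes the sign of $c_1(L)\cap[A]$, so $2i_*(c_1(L)\cap[A])=0$. Topologically, the bundle $X\to\Sigma$ is pulled back from the mapping torus of $\vartheta$. By the Wang sequence of that mapping torus, the kernel of $i_*$ on $H_2(A;\ZZ)$ is contained in
\[
 (1-\vartheta_*)H_2(A;\ZZ)=2\bigl(H_1(\mathcal E;\ZZ)\otimes H_1(\mathcal E;\ZZ)\bigr).
\]
The class $c_1(L)\cap[A]$ is primitive, so it does not lie in this subgroup. Hence $[\bX_0]^{\vir}$ has order exactly two.
\end{proof}

\begin{rem}\label{rem:Park}
The following is a topological version of \cite[Remark~5.2.4]{Park}. Let $B$ be the total space of $\cO(1)\oplus\cO(-1)$ over $\mathbb P^1$. Let $\bX=\mathbb P^1$ be the zero section, with the relative symplectic form $2\,d_Bz_1\,d_Bz_2$ on its Koszul presentation. Its relative virtual dimension is $-2$, and its potential is the quadratic function on $B$. We have
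\[
 H^{\rel}_{-2}(X/B;\ZZ)=H^2_X(B;\ZZ)=0.
\]
After base change to $\mathbb P^1\subset B$, however, the class of Theorem~\ref{thm:C} is $\pm c_1(\cO(1))\ne0$ in $H^2(\mathbb P^1;\ZZ)$. So there is no relative class over all of $B$ which is compatible with base change.
\end{rem}

\end{document}
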